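# The Teichmüller space of an elliptic surface is highly connected

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Teichmüller space of elliptic surfaces with a section and $12n$ nodal fibres over a curve of genus $q$ is $(4n-2q-1)$-connected. Hence, for $q<2n$, the orbifold fundamental group of the moduli space is the group of topological symmetries of the base and its monodromy local system. In particular, every mapping class of the base that lifts to a fibre-preserving diffeomorphism is an algebraic monodromy. For nodal fibrations over $\mathbf P^1$ this answers a question of Lönne, and shows that the group of liftable braids is finitely presented.

## 1. Introduction

Let $\pi:X\to S$ be an elliptic surface with a section over a curve of genus $q$. Assume that its singular fibres are $12n$ irreducible nodal curves, so that $n=\chi(\mathcal O_X)\ge1$. Let $P\subset S$ be the set of critical values, let $S^\circ=S\setminus P$, and let $V$ be the local system on $S^\circ$ formed by the first homology of the fibres.

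Let $\Gamma$ be the group of isotopy classes of pairs $(\phi,\Phi)$. Here $\phi$ is an orientation-preserving diffeomorphism of $(S,P)$, and $\Phi$ is a symplectic automorphism of $V$ covering $\phi$. There is an exact sequence
$$1\to\{\pm1\}\to\Gamma\to \mathrm{Br}(\pi)\to1,$$
where $\mathrm{Br}(\pi)\subset\mathrm{Mod}(S,P)$ is the stabilizer of the conjugacy class of the monodromy representation. By Moishezon's lifting theorem, $\mathrm{Br}(\pi)$ consists exactly of the classes that lift to fibre-preserving diffeomorphisms of $X$ ([Mo]; see [J1, Theorem 2.1]).

Let $\mathcal M$ be the moduli stack of elliptic surfaces with section that have the topological type of $\pi$. A *marking* of such a surface is an isotopy class of identifications of its base, critical values and local system with $(S,P,V)$. The marked surfaces form the *Teichmüller space* $\mathcal T$, and $\mathcal M=[\mathcal T/\Gamma]$. So there is a homotopy fibration
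$$\mathcal T\to\mathcal M\to B\Gamma .$$
Thus $\mathcal T$ measures the difference between algebraic and smooth families of elliptic fibrations.

### Previous results

* Moishezon [Mo] for $q=0$, and Matsumoto [Ma] in general, showed that $q$ and $n$ determine the topological type of the fibration.
* Lönne [L1] showed that, *on the homology lattice*, the algebraic monodromy group of an elliptic surface agrees with the image of the diffeomorphism group up to index two.
* Lönne [L2] then computed the algebraic monodromy in the braid group, for $q=0$ and fibres of types $I_1$ and $I_0^*$. He asked whether it is the whole group realized by differentiable families. He proved this when there are at most six nodal fibres, which excludes every fibration whose singular fibres are all nodal.
* Jackson [J1] proved that $\mathrm{Br}(\pi)$ has infinite index in $\mathrm{Mod}(S^2,P)$, and in [J2] that it has trivial normal core.

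Groups of liftable braids also arise in symplectic topology [Do, AMP]. I know of no earlier proof that $\mathrm{Br}(\pi)$ is finitely generated, even for the rational elliptic surface.

### New results

**Theorem A.** *Let $\kappa=4n-2q$, and assume $\kappa>0$. Then $\mathcal T$ is $(\kappa-1)$-connected. Equivalently, the map $\mathcal M\to B\Gamma$ is $\kappa$-connected.*

Since $\kappa$ is even, $\mathcal T$ is simply connected whenever $q<2n$. This includes every $n\geq1$ when the base is $\mathbf P^1$.

**Corollary B.** *Assume $q<2n$.*

1. *Monodromy is an isomorphism $\pi_1^{\rm orb}(\mathcal M)\cong\Gamma$. Moreover $\pi_i(\mathcal M)=0$ for $2\le i<\kappa$.*
2. *The groups $\Gamma$ and $\mathrm{Br}(\pi)$ are of type $F_\kappa$. In particular they are finitely presented.*
3. *Consider a smooth family of genus one Lefschetz fibrations of the type of $\pi$, over a manifold of dimension at most $\kappa$. Its family of triples $(S,P,V)$ comes from a continuous family of algebraic elliptic surfaces. In dimensions below $\kappa$, this realization is unique up to homotopy.*
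4. *If $q=0$, then $\mathrm{Br}(\pi)$ equals Lönne's algebraic braid monodromy group. Thus, in suitable standard coordinates on $(S^2,P)$, it is generated by the half twists $\sigma_{ij}$ with $i\equiv j \pmod 2$ and the cubes $\sigma_{ij}^3$ with $i\not\equiv j\pmod 2$.*

We make no claim for $q\ge 2n$, for other types of singular fibre, or for diffeomorphisms that do not preserve the fibration.

### Method

We pull back the Farey tessellation by the period map and obtain a graph in $S$. Such graphs are closely related to the charts of [KMMW] and the skeletons of [De]. The graph also makes sense for an arbitrary smooth equivariant map to the upper half-plane, and those maps form a contractible space.

A cycle of the graph can be broken by joining it with a band to a tree component. There are so many tree components that this can be done in families, both for smooth maps (§4) and for holomorphic maps (§6). When the graph is a forest, Riemann–Roch compares the two kinds of map (§5). The use of complexes of tethers follows [HW], and the parametrized surgery is in the spirit of Galatius and Randal-Williams.

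Throughout, "$(-1)$-connected" means nonempty, and lower connectivity is no condition.

## 2. Period maps and walls

Let $\mathcal H\to S^\circ$ be the flat bundle of upper half-planes $\mathbb H$ associated with $V$. A *period map* is a section $\tau$ of $\mathcal H$ that is holomorphic for some complex structure on the oriented surface $S$.

Near $p\in P$, choose a basis in which the monodromy is $\tau\mapsto\tau+1$. Then $e^{2\pi i\tau}$ is bounded and has winding number one, so it is a local coordinate at $p$. By Kodaira's construction [Ko], $\mathcal T$ is the space of period maps modulo isotopies of $(S,P)$.

The complex structure on $S$ is pulled back from $\mathbb H$. So period maps can be treated topologically, as sections that are locally orientation-preserving branched coverings and have the above form near $P$.

As for any Hurwitz space, $\mathcal T$ is a complex manifold whose local coordinates unfold the critical points (compare the appendix of [CDF]). At a critical point $x$ of local degree $o=o(x)$, one replaces $z^o$ by
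$$z^o+c_{o-2}z^{o-2}+\dots+c_0 .$$
The complex dimension $m$ of $\mathcal T$ is the number of critical points, counted with multiplicity.

Call the edges of the Farey tessellation of $\mathbb H$ *walls*. Distinct walls are disjoint. In $\mathrm{PSL}_2(\mathbb Z)$, a wall has stabilizer $\mathbb Z/2$ and a triangle has stabilizer $\mathbb Z/3$. For any section $\sigma$ of $\mathcal H$, put
$$K(\sigma)=P\cup\sigma^{-1}(\text{walls}).$$
The components of $S\setminus K(\sigma)$ are called *regions*.

For a period map, $K(\tau)$ is a finite graph. Its leaves are exactly the points of $P$, because high in the cusp the walls are the lines $\operatorname{Re}\tau\in\mathbb Z$. Its other vertices are the critical points $x$ lying over walls, and these have valence $2o(x)$. Hence
$$\chi(K(\tau))=6n-\sum_x\,(o(x)-1).\tag{1}$$
A graph has at least as many tree components as its Euler characteristic. By the maximum principle, no cycle of $K(\tau)$ bounds a disc in $S^\circ$. Let
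$$\mathcal T_0=\{\tau\in\mathcal T: K(\tau)\text{ is a forest}\}.$$
This is an open subset of $\mathcal T$.

**Cutting and gluing.** We shall cut period maps along $K(\tau)$, or along the preimage of a similar invariant system of curves. Each piece maps properly to its target domain, so each of its boundary circles passes through $P$. We label the pieces and their sides by their targets. Conversely, branched coverings on the pieces that agree along the cuts glue to a period map.

This is compatible with markings. The pieces are $\pi_1$-injective in $S^\circ$, because a disc in $S^\circ$ cannot contain a boundary circle. Suppose a homeomorphism of $(S,P)$ is isotopic to the identity and preserves the labelled pieces. Then it fixes the homotopy class of every path between corners of a piece, so it is isotopic to the identity on each piece.

## 3. Two connectivity lemmas

### Branched coverings of a triangle

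A *triangular piece* consists of:

* a compact connected oriented surface $R$ of genus $g$ with $b\ge1$ boundary circles, the $i$-th of which has $d_i\ge1$ corners;
* a flat bundle of triangles over $R$ with structure group $\mathbb Z/3$;
* an assignment of a side of the triangle to each side of $R$, advancing by one at each corner.

The product of the boundary holonomies is trivial, so $\sum d_i=3k$ for an integer $k$. Let $Y(R)$ be the space of sections that are orientation-preserving branched coverings and map each side homeomorphically to its assigned side, modulo isotopies of $R$ fixing the corners.

**Lemma 1.** *$Y(R)$ is $(k-2g-1)$-connected. The analogous space of branched coverings of a bigon by a $2k$-gon is contractible.*

*Proof.* We may assume $k\ge2g$. Identify the triangle equivariantly with the unit disc, and extend the covering over the exterior of the disc by attaching punctured discs to $R$.

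We obtain a marked compact Riemann surface $(C,x_1,\dots,x_b)$ and a multivalued function on it. The function has prescribed monodromy in the cube roots of unity, and a pole of order $d_i/3$ at $x_i$. Its critical values lie in the unit disc. Rescaling by positive reals shows that dropping this last condition does not change the homotopy type, so we drop it.

For fixed $(C,x_i)$, these functions are the sections, nonzero at every $x_i$, of a line bundle $L$ with $L^3=\mathcal O(\sum d_ix_i)$. The degree of $L$ is $k$. The functions therefore form the complement $M$ of $b$ hyperplanes in $H^0(L)\cong\mathbb C^{k-g+1}$.

The marking of the $i$-th boundary circle gives a direction at $x_i$, in the universal cover of the circle of directions, along which the function has a prescribed argument. This is the same as a real lift of the argument of its leading coefficient. So the fibre of $Y(R)$ over $(C,x_i)$ is
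$$M\times_{(S^1)^b}\mathbb R^b,$$
the homotopy fibre of the map $M\to(S^1)^b$ given by these arguments.

Put $u=k-2g+1$. By Riemann–Roch, any $u$ or fewer of the hyperplanes are independent. If $b\le u$, then $M\to(S^1)^b$ is a homotopy equivalence. Otherwise, let $M'$ be the intersection of $M$ with a general $u$-dimensional linear subspace.

* The inclusion $M'\to M$ is $(u-1)$-connected, by the Zariski–Lefschetz theorem [HL].
* The arrangement defining $M'$ is generic. By Hattori's theorem [Ha], the map $M'\to (S^1)^b$ is equivalent to $S^1$ times the inclusion of the $(u-1)$-skeleton of $(S^1)^{b-1}$.

Thus $M\to(S^1)^b$ is $(u-1)$-connected, and its homotopy fibre is $(k-2g-1)$-connected.

The map from $Y(R)$ to the contractible Teichmüller space of $(C,x_i)$ is a submersion, hence a microfibration. A microfibration with $a$-connected fibres is $(a+1)$-connected [GRW, Proposition 2.6]. This proves the first claim, except when $g=0$ and $b\le2$. In those cases the fibre above is contractible. Its quotient $Y(R)$ by the free proper action of the contractible group $\widetilde{\mathrm{Aut}}(C,x_i)$ is then contractible too.

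For a $2k$-gon over a bigon, the same construction gives the space of monic centred polynomials of degree $k$. ∎

### Tethers

Let $A\subset S$ be a compact subpolyhedron, and let $T_1,\dots,T_r$ be distinct contractible components of $A$. Choose some open intervals, called *gates*, in the edges of the other components, each with a chosen side. Assume that every component of $S\setminus A$ adjacent to some $T_i$ lies on the chosen side of a gate.

A *tether* is an embedded arc that leaves a gate on its chosen side, ends on some $T_i$, and otherwise misses $A$. Its initial point is its *foot*. Suppose that certain tethers are called *admissible*, and that

$(*)$ every tether to $T_i$ can be made admissible by changing it in an arbitrarily small neighbourhood of $T_i$.

Let $\mathcal A$ be the simplicial complex whose simplices are the sets of disjoint admissible tethers ending on distinct $T_i$. We allow one tether to be represented by several vertices.

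**Lemma 2.** *$\mathcal A$ is $(r-2)$-connected.*

*Proof.* We use induction on $r$. The cases $r\le1$ are clear.

Let $\mathcal A'$ be the full subcomplex on the tethers that do not end on $T_1$. The link of a tether ending on $T_1$ is a complex of the same kind for $r-1$ components, obtained by adding that tether to $A$. So $\mathcal A$ is obtained from $\mathcal A'$ by coning off $(r-3)$-connected subcomplexes, and the pair $(\mathcal A,\mathcal A')$ is $(r-2)$-connected. It remains to contract any finite subcomplex $Z\subset\mathcal A'$ inside $\mathcal A$.

Choose an admissible tether $\alpha$ to $T_1$, transverse to the tethers of $Z$ and with a different foot. If it meets none of them, then $Z$ lies in its star. Otherwise, let $y$ be the crossing nearest to $T_1$ along $\alpha$, and let $\beta\in Z$ pass through $y$.

Let $\beta'$ run parallel to $\beta$, with a detour along the last segment of $\alpha$ and around $T_1$, so that $T_1$ lies between $\beta$ and $\beta'$. Let $\gamma$ run from the gate to $T_1$ between $\beta$ and $\beta'$. Make $\beta'$ and $\gamma$ admissible using $(*)$.

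Every neighbour of $\beta$ in $Z$ misses $\beta$, the last segment of $\alpha$, the component $T_1$, and the component on which $\beta$ ends. If the construction is thin enough, it is therefore adjacent to both $\beta'$ and $\gamma$. Also, $\gamma$ is adjacent to $\beta$ and to $\beta'$.

Replacing $\beta$ by $\gamma$, and then by $\beta'$, is thus a homotopy of $Z$ in $\mathcal A$. It ends in $\mathcal A'$ and reduces the number of crossings with $\alpha$. Repeating this moves $Z$ into the star of $\alpha$. ∎

In both applications, each $T_i$ meets $P$, and the essential condition for admissibility is this: *the two ends of the tether lie over the same wall when $\mathcal H$ is trivialized along it.*

To check $(*)$, let the end of the tether spiral around $T_i$. Each time it passes around a point of $P$, the wall under the end moves on to the next side of the triangle. So all three sides are attained.

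## 4. Removing cycles from smooth sections

Fix small disjoint closed *standard discs* around the points of $P$. On each, fix a section of the form $\frac1{2\pi i}\log z$. Let $\mathcal S$ be the space of smooth sections of $\mathcal H$ that agree with these on the standard discs. It is contractible, by fibrewise geodesic homotopy.

Let $\mathcal S_0\subset\mathcal S$ consist of those $\sigma$ for which $K(\sigma)\setminus P$ has a neighbourhood in $S^\circ$ whose loops are all null-homotopic in $S^\circ$. This subset is open.

**Proposition 3.** *$\mathcal S_0$ is $(6n-2)$-connected.*

We shall deform any map of pairs
$$(D^\mu,\partial D^\mu)\to(\mathcal S,\mathcal S_0),\qquad t\mapsto\sigma_t,\qquad \mu\le6n-1,$$
into $\mathcal S_0$, through maps of pairs.

### General position

Locally, $K(\sigma_t)$ is the zero set of a smooth function. Germs that are not finitely determined form a set of infinite codimension. So in a generic family every $K(\sigma_t)$ is a finite graph, possibly with circles and isolated points. A singular point $x$ at which the function vanishes to order $o(x)$ has even valence at most $2o(x)$.

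A singular point of order $o$ imposes $o(o+1)/2-2\ge o-1$ conditions on $t$. By multijet transversality, the set of $t$ with $\sum(o(x)-1)\ge\ell$ has dimension at most $\mu-\ell$. Discarding isolated points and counting as in (1), we obtain:

**(G)** The parameters $t$ for which $K(\sigma_t)$ has at most $6n-\ell$ tree components meeting $P$ form a set of dimension at most $\mu-\ell$.

### A complexity

Choose a compact $\mathbb Z/3$-invariant subset of an open Farey triangle, and let $B$ be the union of its translates. Take it so large that the image of each standard disc meets $\operatorname{int}B$.

A region is *deep* if it meets $\sigma^{-1}(B)$, and *strictly deep* if it meets $\sigma^{-1}(\operatorname{int}B)$. Regions adjacent to $P$ are strictly deep. A point of $K(\sigma)\setminus P$ is *good* if $\sigma$ is transverse to the wall there and the regions on both sides are strictly deep.

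Call $\sigma$ *tame* if the points of $K(\sigma)\setminus P$ that are not good lie in the interior of a finite disjoint union $D$ of closed discs in $S^\circ$. A region that is not strictly deep then lies in $D$, since its boundary does.

Tameness is an open condition, and it is preserved when $B$ is enlarged. Each member of a generic family is tame for large $B$. By compactness, we can fix $B$ so that our whole family is tame.

Let $\Omega=\Omega(\sigma)$ be the union of the finitely many deep regions. With coefficients in $\mathbb F_2$, define
$$c(\sigma)=\dim H_1(S,\Omega)=\bigl(\#\pi_0(\Omega)-1\bigr)+\dim\operatorname{coker}\bigl(H_1(\Omega)\to H_1(S)\bigr).$$

When $K(\sigma)$ is a finite graph, we use two more terms.

* A *gate point* is a good point at which a short transversal represents a nonzero class in $H_1(S,\Omega)$.
* A *free component* is a contractible component of $S\setminus\Omega$ that meets $P$.

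Every tree component of $K(\sigma)$ meeting $P$ is free. No gate point lies on a free component or in a standard disc.

**Lemma 4.** *Let $\sigma$ be tame, and let $\sigma'$ be sufficiently close to $\sigma$. In (b)–(d), assume that their sets $K$ are finite graphs.*

*(a) $c(\sigma')\le c(\sigma)$.*

*(b) If $c(\sigma')=c(\sigma)$, the points of $K(\sigma')$ near a given gate point of $\sigma$ are gate points.*

*(c) If $p\in P$ lies on a free component $T$ of $\sigma$, then it lies on a free component of $\sigma'$ contained in a small neighbourhood of $T$.*

*(d) If $\sigma\notin\mathcal S_0$, every region adjacent to $P$ has a gate point on its boundary.*

*Proof.* In each deep region $R$, choose a compact connected subsurface $Q_R$. Require it to contain a neighbourhood of $R\cap\sigma^{-1}(B)$ and to have the same image in $H_1(S)$ as $R$. We may enlarge it to contain any given compact subset of $R$. Put $Q=\bigcup Q_R$, so that $H_1(S,Q)=H_1(S,\Omega)$.

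(a) The set $Q$ misses $K(\sigma')$, and every deep region of $\sigma'$ contains some $Q_R$. So the number of deep regions does not increase. If $R$ is strictly deep, then $Q_R\subset\Omega(\sigma')$. The other deep regions lie in $D$ and contribute nothing to $H_1(S)$. So the cokernel does not increase either.

(b) Equality forces $Q\subset\Omega(\sigma')$. The map $H_1(S,Q)\to H_1(S,\Omega(\sigma'))$ is onto, hence bijective. So the class of a transversal with ends in $Q$ remains nonzero.

(c) Let $R$ be the region surrounding $T$. Choose a small disc $N$ around $T$ with $\partial N\subset Q_R$. No deep region of $\sigma'$ is contained in $N$. So the components of $S\setminus\Omega(\sigma')$ inside $N$ have no holes, and are contractible.

(d) Let $R$ be adjacent to $P$. A good boundary point of $R$ with a different region on its other side is a gate point. Suppose there is none. Since $S\setminus D$ is connected, $R$ then lies on both sides of every point of $K(\sigma)\setminus(P\cup D)$.

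The graph has a cycle that is essential in $S^\circ$, and this cycle has a point outside $D$. The transversal at that point crosses the cycle once, and the cycle misses $\Omega$. So the point is a gate point. ∎

### Band moves

We use the setting of Lemma 2. Let $A$ be the union of $S\setminus\Omega$ and the standard discs. The $T_i$ are the free components together with their standard discs. The gates are the intervals of gate points, with both sides allowed.

A tether is admissible if it is smooth and transverse to $K$, its ends lie over the same wall, and it ends on an arc of good points issuing from $P$, outside the standard discs. Property $(*)$ holds by spiralling.

In a thin rectangle around an admissible tether, $\sigma$ takes values in two adjacent triangles, and $K$ consists of two short arcs. The *band move* is the homotopy of $\sigma$, supported in this rectangle, that does the following. It drags the first arc along the tether until the two arcs meet in an ordinary crossing. Then it reconnects them the other way.

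We let the rectangle extend so little beyond the ends of the tether that those parts miss $\sigma^{-1}(B)$. The choices involved form a contractible space, so band moves can be made continuously in families.

Suppose we perform band moves, each to any extent, along the tethers of a simplex of $\mathcal A$. Then:

**(i)** The section remains tame, since only finitely many new points fail to be good.

**(ii)** The complexity $c$ does not increase. Cutting regions along tethers to distinct free components changes neither $\pi_0(\Omega)$ nor the image of $H_1(\Omega)$ in $H_1(S)$, because paths can be rerouted around those components. The cut regions are adjacent to $P$, so they remain deep. A completed move then adds a 1-handle to $\Omega$.

**(iii)** If some move is completed, $c$ decreases. The core of its 1-handle represents the class of the transversal at the gate, since the transversal to a free component represents zero.

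**(iv)** A section in $\mathcal S_0$ remains in $\mathcal S_0$. The rectangles attach distinct free components to other components, so they create no essential loop.

Statements (i), (ii) and (iv) do not require the feet to be gate points. It is enough that they are good points lying on none of the free components used. By Lemma 4(c), this weaker condition is open.

### Proof of Proposition 3

Let the family be generic and tame. Suppose that the compact set $\{t:\sigma_t\notin\mathcal S_0\}$ is nonempty. Let $c_0$ be the maximum of $c$ on it, and let $F$ be the subset where this maximum is attained. By Lemma 4, $F$ is compact and $c_0\ge1$.

For $t\in F$, let $\mathcal A_t$ be the following version of the tether complex. Its vertices are the smooth arcs that cross $K(\sigma_t)$ transversally in exactly two interior points, with an admissible tether between them. Vertices span a simplex when their tethers do.

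Let $r(t)$ be the number of free components. By Lemmas 2 and 4(d), $\mathcal A_t$ is $(r(t)-2)$-connected. By Lemma 4(b,c), each simplex of $\mathcal A_t$ belongs to $\mathcal A_{t'}$ for all nearby $t'\in F$.

Regard all the $\mathcal A_t$ as subcomplexes of the complex of all sets of at most $6n$ arcs, with its complete $\ell^1$ metric. They form a lower semicontinuous, equi-locally contractible family of closed sets. For such a family over a compact metric space, Michael's theorem [Mi, Theorem 1.2] says the following. A continuous selection on a closed subset extends to the whole space, provided the complement has dimension at most $a+1$ and the sets over the complement are $a$-connected.

The sets $F_\ell=\{t\in F:r(t)\le6n-\ell\}$ are closed, and $F_0=F$. By (G), $\dim F_\ell\le\mu-\ell$. Over $F_\ell\setminus F_{\ell+1}$, the complexes are $(6n-\ell-2)$-connected. Since $\mu\le6n-1$, downward induction on $\ell$ gives a continuous selection on $F$.

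Let $\lambda_\gamma(t)$ be the barycentric coordinates of this selection. The compact sets
$$E_\gamma=\{t\in F:\lambda_\gamma(t)\ge1/(6n)\}$$
cover $F$, and only finitely many are nonempty. If several of them contain $t$, their arcs span a simplex of $\mathcal A_t$.

Choose functions $D^\mu\to[0,1]$ equal to $1$ on $E_\gamma$ and supported sufficiently close to $E_\gamma$. Perform the band move along $\gamma$ to the extent given by the corresponding function. By (i)–(iv), this is a homotopy of maps of pairs. Afterwards every member of the family is tame, and either lies in $\mathcal S_0$ or has $c<c_0$.

These conditions are open, so we can make the family generic again and repeat. After at most $c_0$ steps, the family lies in $\mathcal S_0$. Since $\mathcal S$ is contractible, the proposition follows. ∎

## 5. Period maps whose graph is a forest

A *polygon system* is a disjoint union $W\subset S$ of closed discs, with $P\subset\partial W$ and each disc meeting $P$. The points of $P$ are the corners. It carries two kinds of label:

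* a flat choice of Farey triangle over the complement of $W$;
* a flat choice of wall over each disc.

We require that the triangles along successive sides of a disc are alternately the two triangles adjacent to its wall.

A noncrossing partition of the corners of each disc into blocks of even size defines a smaller polygon system, called a *subdivision*. It inherits the labels. Let $\mathcal P$ be the set of isotopy classes of polygon systems, ordered by $W\le W'$ if $W$ is a subdivision of $W'$. A subdivision of $W'$ is determined by the partition of $P$ that it induces. So chains in $\mathcal P$ correspond to isotopy classes of nested polygon systems.

Give $\mathcal P$ the topology whose open sets are the downward closed sets. By McCord [Mc], the map $|\mathcal P|\to\mathcal P$ that sends each open simplex of the order complex to its smallest vertex is a weak equivalence.

**A continuous map $w:\mathcal S_0\to\mathcal P$.** Given $\sigma\in\mathcal S_0$, take a small surface neighbourhood $N$ of $K(\sigma)\setminus P$ that is a sector near each point of $P$. Its loops are null-homotopic in $S^\circ$. So the components not adjacent to $P$ lie in discs in $S^\circ$, and we discard them. In each remaining component, all boundary circles but one bound discs in $S^\circ$, and we fill these in.

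The result is a polygon system, labelled by $\sigma$. Shrinking $N$ subdivides it, so its class is eventually constant. Call this class $w(\sigma)$. A neighbourhood $N$ for $\sigma$ also serves for every nearby $\sigma'$, so $w(\sigma')\le w(\sigma)$. Thus $w$ is continuous.

The same rule defines a continuous map $w:\mathcal T_0\to\mathcal P$.

**Lemma 5.** *The map $w:\mathcal T_0\to\mathcal P$ is $\kappa$-connected.*

*Proof.* Choose an invariant family of disjoint lens-shaped neighbourhoods of the walls, increasing with $\varepsilon\in(0,1)$ and shrinking to the walls as $\varepsilon\to0$. For example, bound each lens by geodesics from the two ends of its wall to one point on each side. Let $W_\varepsilon(\tau)$ be the union of $P$ and the preimage of the lenses.

Let $U_\varepsilon\subset\mathcal T$ be the open set on which no critical value lies on the boundary of a lens and $W_\varepsilon(\tau)$ is a union of discs. Then $W_\varepsilon(\tau)$ is a polygon system, and $K(\tau)$ is a forest because none of its cycles bounds a disc. Conversely, each $\tau\in\mathcal T_0$ lies in $U_\varepsilon$ for small $\varepsilon$. So the $U_\varepsilon$ form an open cover of $\mathcal T_0$.

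For $\varepsilon_0<\dots<\varepsilon_p$, the intersection $U_{\varepsilon_0}\cap\dots\cap U_{\varepsilon_p}$ is a disjoint union indexed by the chains $W_0\le\dots\le W_p$ in $\mathcal P$. By cutting and gluing, the part belonging to a given chain is a product, with one factor for each piece.

* The polygons of $W_0$ and the components of $W_{i+1}\setminus W_i$ are discs mapping to bigons. Their factors are contractible, by Lemma 1.
* The complement of $W_p$ is one triangular piece, of genus $q$ and with $12n$ corners. Here $k=4n$, so its factor is $(\kappa-1)$-connected, by Lemma 1.

Let $\mathcal C$ be the realization of the ordered Čech complex of the cover. The map $\mathcal C\to\mathcal T_0$ is a weak equivalence. Order $\mathcal P\times(0,1)$ by putting $(W,\varepsilon)<(W',\varepsilon')$ if $W\le W'$ and $\varepsilon<\varepsilon'$. The description above gives a map
$$\mathcal C\to|\mathcal P\times(0,1)|$$
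that is $\kappa$-connected in each simplicial degree, and hence $\kappa$-connected. The projection $|\mathcal P\times(0,1)|\to|\mathcal P|$ is an equivalence by Quillen's Theorem A, because the preimage of each $\mathcal P_{\le W}$ is directed.

Finally, $w(\tau)\le W_\varepsilon(\tau)$ on $U_\varepsilon$. So the two maps $\mathcal C\to\mathcal P$, through $\mathcal T_0$ and through $|\mathcal P|$, are pointwise comparable. They are therefore homotopic. ∎

**Proposition 6.** *$\mathcal T_0$ is $(\kappa-1)$-connected.*

*Proof.* It is nonempty by Proposition 3 and Lemma 5. Let $f:S^i\to\mathcal T_0$ be a map of a sphere, with $0\le i<\kappa$.

The universal curve over the Teichmüller space of $(S,P)$ is smoothly trivial, so $f$ is represented by a family of smooth sections of $\mathcal H$. At each point of $P$, each member gives a local coordinate with a branch of its logarithm. The space of such germs is contractible. By isotopy extension, we can therefore arrange that the family lies in $\mathcal S_0$, for sufficiently small standard discs.

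Since $i\le4n-1\le6n-2$, Proposition 3 shows that $w\circ f$ is null-homotopic. By Lemma 5, so is $f$. ∎

## 6. Period maps whose graph has cycles

**Proposition 7.** *For every local system $\mathcal L$ of abelian groups on $\mathcal T$, we have $H_i(\mathcal T,\mathcal T_0;\mathcal L)=0$ for $i\le\kappa$.*

*Proof.* By Poincaré duality, we must show that
$$H_c^i(\mathcal T\setminus\mathcal T_0;\mathcal L)=0\qquad\text{for } i\ge2m-\kappa.\tag{2}$$
We cut $\mathcal T\setminus\mathcal T_0$ into locally closed sets and prove (2) for each of them. In this proof, "vertex" means a vertex of $K(\tau)$ that is not a leaf.

**Step 1: loose vertices.** Call an edge *cyclic* if it lies on a cycle. A *band vertex* is a 4-valent vertex at which two adjacent half-edges are cyclic and the other two are bridges leading to trees. All other vertices are *structural*.

Moving the critical value of a band vertex off its wall, to the appropriate side, joins the two cyclic half-edges and splits off a tree component. We call this *detaching* the vertex. It is the inverse of the first half of a band move. Moving the critical value to the other side breaks a cycle.

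A *long edge* is a maximal path of cyclic edges whose interior vertices are band vertices. The map $\tau$ is monotone along such a path, including at its band vertices, as the local model $z^2$ shows. A wall has finite stabilizer, so the path cannot close up without passing through a structural vertex. Thus $\tau$ maps each long edge onto a compact geodesic segment, and the long edge has a well-defined midpoint.

Orient each side of a long edge as the boundary of the adjacent region. The "first halves" of the two sides are then disjoint. Call a band vertex *loose* if:

* it lies in the open first half of its long edge, for the side on which its trees are attached; and
* the value of the $j$-invariant there differs from its values at all structural vertices.

The first condition prevents loose vertices on opposite sides of an edge from colliding. The second prevents them from running into a vertex of their own trees.

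**Step 2: the filtration.** Associate to $\tau$ the triple
$$\Bigl(b_1(K(\tau)),\ \sum_{x\text{ structural}}(2o(x)-3),\ \#\{\text{band vertices that are not loose}\}\Bigr).$$
It takes finitely many values. We claim that it is upper semicontinuous for the lexicographic order.

A nearby graph is obtained by replacing each vertex $x$ with a forest whose vertices $y$ satisfy $\sum(o(y)-1)\le o(x)-1$. So $b_1$ does not increase.

If $b_1$ is unchanged, cyclic edges remain cyclic, and each band vertex either remains a band vertex or is detached. The second entry then drops, unless all structural vertices persist.

If they all persist, loose vertices remain loose or are detached, because looseness is an open condition. So the third entry does not increase. This proves the claim.

The argument also shows that, on a level set of the triple, the only local change in the graph is the detaching of loose vertices. Let $K^\flat(\tau)$ be the labelled graph obtained by detaching all loose vertices. Its isotopy class is locally constant on each level set.

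By the long exact sequences for compactly supported cohomology, it suffices to prove (2) for each set
$$F=\{\tau:K^\flat(\tau)=K_0\},\qquad b_1(K_0)>0,$$
within a level set. Let $v$ be the number of vertices of $K_0$, and put
$$\ell=\sum_{x\in K_0}(o(x)-1).$$
Every cycle contains a structural vertex, so $\ell\ge v\ge1$.

**Step 3: the fibres of $F$.** Recording the positions of the critical values of the vertices of $K_0$ along their walls gives a map $F\to\mathbb R^v$. Let $Z$ be a nonempty fibre.

Define the gates of $K_0$ to be the open first halves of the sides of its long edges, with finitely many points removed. We remove the vertices of $K_0$, and the points whose $j$-value is that of a structural vertex.

Every region $R$ of $K_0$ faces a gate. Otherwise all its boundary edges would be bridges, and $R$ would lie on both sides of each. Its closure would then be all of $S$, and $K_0$ would be a forest.

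A point of $Z$ consists of the following data for each region $R$:

* an isotopy class $\theta$, possibly empty, of disjoint admissible tethers from the gates facing $R$ to distinct tree components of $K_0$;
* the positions of their feet in the gates;
* a point of $Y(R_\theta)$, where $R_\theta$ is $R$ with these tethers pinched to points and cut open.

Here admissible means that the ends lie over the same wall. In an isotopy, the feet slide within the gates and the other ends slide along sides of the trees. Each side of a tree covers a whole wall, so the position of a foot determines the point of the tree to which it is glued.

The data for different regions are independent, by the two conditions in Step 1. Hence
$$Z=\prod_R\overline Y(R),$$
where $\overline Y(R)$ is the space of data for $R$.

In the local coordinates of §2, the critical value of each loose vertex ranges over a closed half-plane, while the critical points inside regions unfold freely. So each $\overline Y(R)$ is an oriented manifold with corners, its faces are indexed by the systems $\theta$, and
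$$\dim_{\mathbb R}Z=2(m-\ell).$$

**Step 4: connectivity of the fibres.** Let $R$ have genus $g_R$ and $3k_R$ corners, and let it be adjacent to $r_R$ tree components of $K_0$. Each tree has at least two leaves, so $k_R\ge\frac23r_R$.

The open face indexed by $\theta$ is the product of $Y(R_\theta)$ with a convex set of ordered positions of feet. The piece $R_\theta$ has the same genus and corners as $R$. By Lemma 1, every closed face, including $\overline Y(R)$ itself, is $(k_R-2g_R-1)$-connected.

The boundary $\partial\overline Y(R)$ is covered by the closed facets. A system of disjoint arcs is determined up to isotopy by its members. So the nonempty intersections of facets are the closed faces, and the nerve is the complex of isotopy classes of admissible tethers in $R$.

Finitely many isotopy classes have representatives in minimal position. So any sphere in this nerve lifts to the complex of Lemma 2, and the nerve is $(r_R-2)$-connected.

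By the nerve theorem [Bj], $\partial\overline Y(R)$ is $\min(r_R-2,\ k_R-2g_R-1)$-connected. Hence, up to homotopy, $\overline Y(R)$ is obtained from its boundary by attaching cells of dimension at least
$$\nu_R=\max\bigl(0,\min(r_R,\ k_R-2g_R)\bigr)\ \ge\ \tfrac23r_R-2g_R .$$

By (1), $\sum r_R\ge6n-\ell$. Also $\sum g_R\le q$. So $Z$ is obtained from $\partial Z$ by attaching cells of dimension at least
$$\sum_R\nu_R\ \ge\ \tfrac23(6n-\ell)-2q\ =\ \kappa-\tfrac23\ell .$$
By Poincaré–Lefschetz duality,
$$H_c^i(Z;\mathcal L)=0\qquad\text{for } i>2(m-\ell)-\kappa+\tfrac23\ell .$$

Now apply the Leray spectral sequence with compact supports to $F\to\mathbb R^v$. Since $v\le\ell$, it gives
$$H_c^i(F;\mathcal L)=0\qquad\text{for } i>2m-\kappa-\tfrac13\ell .$$
As $\ell\ge1$, this proves (2). ∎

## 7. Proofs of the main results

**Proof of Theorem A.** We have $\kappa\ge2$, so $\mathcal T_0$ is simply connected by Proposition 6. Proposition 7 in degree zero shows that $\mathcal T$ is connected.

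Apply Proposition 7 in degree one with $\mathcal L=\mathbb Z[\pi_1\mathcal T]$. It shows that the preimage of $\mathcal T_0$ in the universal cover of $\mathcal T$ is connected. Hence $\pi_1\mathcal T_0\to\pi_1\mathcal T$ is onto, and $\mathcal T$ is simply connected.

Propositions 6 and 7 give $H_i(\mathcal T;\mathbb Z)=0$ for $0<i<\kappa$. The Hurewicz theorem completes the proof. ∎

**Proof of Corollary B.** Part 1 follows from the homotopy sequence of $\mathcal T\to\mathcal M\to B\Gamma$.

For part 2, choose a torsion-free subgroup of finite index in $\mathrm{Br}(\pi)$. It acts freely on $\mathcal T$, because it acts freely on the Teichmüller space of $(S,P)$. The quotient is finite over the coarse moduli space of $\mathcal M$, so it is algebraic and has the homotopy type of a finite complex. Its universal cover $\mathcal T$ is $(\kappa-1)$-connected, so the subgroup is of type $F_\kappa$. This property passes to groups containing it with finite index, and to extensions with finite kernel.

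For part 3, the identity component of $\mathrm{Diff}(S,P)$ is contractible, so families of triples $(S,P,V)$ are classified by maps to $B\Gamma$. The claim is then obstruction theory for the $\kappa$-connected map $\mathcal M\to B\Gamma$.

For part 4, when $q=0$ the stack $\mathcal M$ is the quotient of the space of Weierstrass equations with reduced discriminant by a connected group. So the fundamental group of that space maps onto $\pi_1^{\rm orb}(\mathcal M)$, and by part 1 onto $\mathrm{Br}(\pi)$. Conversely, every algebraic monodromy is liftable. Thus $\mathrm{Br}(\pi)$ is the algebraic braid monodromy group, which has the stated generators by the Main Theorem of [L2]. ∎
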